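\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\title[Quasi-ergodicity for the quintic NLS]{Arnold diffusion and quasi-ergodicity for the quintic Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
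We consider the defocusing quintic Schr\"odinger equation on the circle, possibly with a cubic term, and with no external parameter. We prove that its flow is topologically transitive, modulo Galilean boosts, on the spheres of constant mass of the Wiener algebra. Given any two states of equal mass, small or large, an arbitrarily small perturbation of the first one evolves arbitrarily close to a boost of the second one. It follows that a Baire generic solution is global and unbounded, and that its modulus approaches every profile allowed by the mass. The proof uses finitely many high frequency modes of tiny amplitude which, by Arnold diffusion, empty the low modes whatever their own dynamics may be.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the behavior, on unrestricted time scales, of non-integrable Hamiltonian PDEs on compact domains. Two pictures compete in this subject. Perturbation theory says that many solutions behave like those of an integrable system. The quasi-ergodic hypothesis says that some orbits go everywhere the conservation laws allow. Since Arnold's example \cite{Arn64} one expects both pictures to be correct, the first in the sense of measure and the second in the sense of category.

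For nonlinear Schr\"odinger equations on the circle the first picture is well documented. Kuksin \& P\"oschel \cite{KP96} used the cubic term to modulate the frequencies and obtained finite dimensional KAM tori. Bourgain \cite{Bou00}, and then Bernier, Faou \& Gr\'ebert \cite{BFG20} by means of rational normal forms, proved that most small smooth solutions keep their Fourier actions for arbitrarily long polynomial times. Invariant tori of infinite dimension, and then of full dimension, were recently constructed in \cite{BGR24,BP26}.

Much less is known about the second picture. On $\T^2$, solutions with large growth of Sobolev norms were found in \cite{CKSTT10}, and infinite growth was recently obtained by Chen \cite{Che26}. On the circle, Gr\'ebert \& Thomann \cite{GT12} showed that the quintic term makes a few modes exchange energy (see also \cite{HP17}). Arnold's mechanism was implemented for resonant models of PDEs on $\T^2$ in \cite{GGMP21}, and for infinite lattices in \cite{GG22}. These orbits start close to the origin or to some other integrable motion. They give no information on the neighborhood of an arbitrary state.

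Let us now turn to the equation
\begin{equation}\tag{NLS}\label{nls}
iu_t=-u_{xx}+\alpha|u|^2u+|u|^4u,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $\alpha\in\R$ is fixed. For $\alpha\neq0$ it is the simplest non-integrable equation covered by \cite{BFG20}, and for $\alpha=0$ it is the equation of \cite{GT12}. We identify $u$ with its Fourier coefficients, we use the measure $\dd x/2\pi$, and we work in the Wiener algebra
$$
\ell^1=\Big\{u\ \Big|\ \|u\|:=\sum_{a\in\Z}|u_a|<\infty\Big\},
$$
which is the endpoint $s=0$ of the scale $\ell^1_s$ of \cite{BFG20}. Its norm controls the $L^2$ and $L^\infty$ norms. Equation \eqref{nls} defines a local flow on $\ell^1$, with analytic flow maps, and smooth solutions are global. The mass $m(u)=\sum|u_a|^2$ is conserved. We set
$$
S_M=\{u\in\ell^1\mid m(u)=M\}.
$$
The equation is invariant under the Galilean boosts, which act on initial data by $u\mapsto e^{iNx}u$, $N\in\Z$, and which are isometries of $S_M$.

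We obtain two results.

$\bullet$ {\bf Transitivity modulo boosts} (Theorem \ref{main}). Every open subset of $S_M$ is carried by the flow so as to meet a boost of any other one. The equation is not perturbed, the mass need not be small, and the two states are arbitrary.

$\bullet$ {\bf Generic solutions} (Theorem \ref{generic}). For a dense $G_\delta$ set of data the solution is global and its orbit is dense modulo boosts. In particular no solution is stable in $\ell^1$. This includes $u=0$, the plane waves and the KAM tori.

We are not aware of an earlier transitivity theorem for a given nonlinear Schr\"odinger equation. The quintic term is essential: for the defocusing cubic equation, Birkhoff coordinates \cite{GK14} confine the orbit of a small neighborhood of any state close to a compact torus of $L^2$.

Our results have four limitations. We do not remove the boost, and the existence of an orbit dense in $S_M$ itself remains open. We give no estimate of the diffusion time. Our perturbations are small in $\ell^1$ but large in $H^1$, which the conservation of energy makes unavoidable. Finally, we use a decoupling (Lemma \ref{reduction}) which fails for nonlinearities of higher degree.

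\section{Statement of the results and sketch of the proof}

\subsection{Main results}
In the whole paper $M>0$ is fixed and
$$
\tau:=\frac\alpha2+3M\neq0 .
$$
This is no restriction when $\alpha\ge0$, and it excludes one value of the mass when $\alpha<0$.

\begin{theorem}\label{main}
Let $u^0,u^1\in S_M$ and $\delta>0$. There exist an integer $D\geq1$ and a time $T>1/\delta$ with the following property. For every large enough multiple $N$ of $D$, there are a solution $u$ of \eqref{nls}, whose initial datum is a trigonometric polynomial in $S_M$, and a time $T_N=T+O(1/N)$ such that
$$
\|u(0)-u^0\|<\delta\qquad\text{and}\qquad\|u(T_N)-e^{iNx}u^1\|<\delta .
$$
\end{theorem}

This theorem is proved in Section \ref{sec:proof}, together with the next two statements.

\begin{theorem}\label{generic}
There is a dense $G_\delta$ subset of $S_M$ whose elements generate global solutions $u\in C(\R;\ell^1)$ with the following property. For every $v\in S_M$ there exist $t_n\to+\infty$ and $N_n\to+\infty$ such that
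$$
\|e^{-iN_nx}u(t_n)-v\|\longrightarrow0 .
$$
For these solutions,
\begin{itemize}
\item every continuous function $\varrho\ge0$ of mean $M$ is a uniform limit of densities $|u(t_n)|^2$, so that $\limsup_{t\to+\infty}\|u(t)\|_{L^\infty}=\infty$;
\item $u(t_n)\rightharpoonup0$ weakly in $L^2$: all the mass escapes to high frequencies along a sequence of times.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Any two points of $S_M$ are joined, up to arbitrarily small errors, by an orbit with one arbitrarily small jump. Every first integral of \eqref{nls} which is uniformly continuous on the bounded subsets of $S_M$ is constant on $S_M$.
\end{corollary}

\subsection{Sketch of proof}
We add to $u^0$ finitely many small modes and we send their frequencies to infinity. In the limit, distant groups of modes decouple exactly, except for the six-wave resonances that we choose to create. We keep two infinite \emph{blocks} of modes, around the frequencies $0$ and $N$, and a finite set of isolated modes. The mass of the first block is transferred to one isolated mode. The time reversal of the same construction transfers it to the second block, in the shape of $u^1$. What is left in an emptied block no longer interacts with the other block, and this allows us to glue the two halves. There are three difficulties.

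\emph{(i) Nothing is known about the dynamics of a block.} It may be chaotic, with Lyapunov exponents much larger than any rate created by small modes. The usual domination condition of normal hyperbolicity is then false. We restore it by inserting trees of resonances between the hyperbolic modes and the block. Each level of a tree squares the signal, so the block receives a pulse whose tails decay at any prescribed exponential rate.

\emph{(ii) The pulse has to be efficient on every orbit.} By Wiener's Tauberian theorem and compactness, finitely many trees suffice to decrease a Lyapunov function by a fixed amount.

\emph{(iii) The small modes have to handle a mass much larger than their own.} They must be recharged after each pulse. We do this through chains of resonances along which the frequencies double and the fluxes are halved. A tiny change at the end of a chain then pays for any amount of momentum and energy.

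Several tools are borrowed. The high frequency limit in the Wiener algebra is in the spirit of \cite{CDS10}. Finite sets of frequencies with prescribed resonances come from \cite{CKSTT10}, and trees of resonances are used, for another purpose, in \cite{Che26}. That high modes can drive low ones was exploited in negative Sobolev spaces in \cite{CCT03}. Our transition chains follow \cite{Arn64}, in a qualitative form close to that of Gidea, de la Llave \& Seara \cite{GLS20}, and the passages near the saddles are treated as boundary value problems, as in \cite{Shi67}.

\section{General setting}

\subsection{The high frequency limit}
Let $X_1,\dots,X_d$ be indeterminates. A \emph{formal frequency} is a sum $k=k^0+[k]$, where $k^0\in\Z$ and where $[k]$, the \emph{class} of $k$, is a rational linear form in the $X_i$. A family $(k_1,\dots,k_p;l_1,\dots,l_p)$ is \emph{resonant} if $\sum k_i=\sum l_i$ and if the polynomial $\sum k_i^2-\sum l_i^2$ is a constant, called its \emph{defect}. The limit system is
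\begin{equation}\label{limit}
i\dot z_l=(l^0)^2z_l+\alpha\sum z_{k_1}z_{k_2}\bar z_{l_1}+\sum z_{k_1}z_{k_2}z_{k_3}\bar z_{l_1}\bar z_{l_2},
\end{equation}
where the sums run over the resonant families whose last entry is $l$.

\begin{lemma}\label{approx}
Let $z\in C([0,T];\ell^1)$ solve \eqref{limit} and be supported on finitely many classes, with common denominator $D$. For $N\in D\Z$ let $k(N)$ be the value of $k$ at $X_i=N^{3^{i-1}}$, and set
$$
v^N(t,x)=\sum_kz_k(t)\,e^{ik(N)x-i(k(N)^2-(k^0)^2)t}.
$$
If $\|u^N(0)-v^N(0)\|\to0$ as $N\to\infty$, then the solution $u^N$ of \eqref{nls} exists on $[0,T]$ for large $N$, and $\sup_{[0,T]}\|u^N-v^N\|\to0$.
\end{lemma}

\begin{proof}
Insert $v^N$ in Duhamel's formula. The resonant terms cancel by \eqref{limit}. The error is bounded by a sum, over the non-resonant families, of terms
$$
C\sup_{t\le T}\Big|\int_0^te^{i\Omega(N)t'}Z(t')\,\dd t'\Big|,
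$$
where $Z$ is a product of three or five coordinates of $z$ or $\bar z$, and $\Omega$ is a non-constant polynomial of degree at most two in the $X_i$. Distinct monomials of such a degree give distinct powers of $N$, so $|\Omega(N)|\to\infty$. Each term tends to $0$ by the Riemann--Lebesgue lemma, and $\sum\int_0^T|Z|<\infty$. Hence the error tends to $0$. Since $\|v^N\|\le\|z\|$, Gronwall's lemma concludes.
\end{proof}

\subsection{Closed configurations}
A \emph{resonance of classes} is a pair of triples of linear forms with equal sums and equal sums of squares. It is \emph{trivial} if the triples agree up to order. The basic example is a \emph{hexagon}
$$
(o+a,\,o+b,\,o+c\,;\ o-a,\,o-b,\,o-c),\qquad a+b+c=0,
$$
with $a,b$ linearly independent.

\begin{definition}
A \emph{configuration} is given by the following data.
\begin{itemize}
\item A finite set $\Sc$ of classes containing $0$ and $X_1$.
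\item A set $\Sigma$ made of the two \emph{blocks} $\Z$ and $X_1+\Z$, and of one \emph{isolated} frequency in each other class of $\Sc$.
\item A list of resonant sextuples of $\Sigma$ whose classes form distinct hexagons, each with at most one vertex in a block.
\end{itemize}
It is \emph{closed} if every non-trivial resonance of classes with at least five entries in $\Sc$ is in the list, and if the line through $0$ and $X_1$ contains no other point of $\Sc$.
\end{definition}

We also call the listed sextuples hexagons. We identify them with the vectors $R=\sum e_{k_i}-\sum e_{l_i}$, and we write $z^R=\prod z_{k_i}\bar z_{l_i}$. For a function $U$ on $\T$, of mass $m$, we set
$$
K_4=\|U\|_{L^4}^4-2m^2,\qquad K_6=\|U\|_{L^6}^6-9m\|U\|_{L^4}^4+12m^3,
$$
and
$$
H_b(U)=\|U_x\|_{L^2}^2+\tau K_4+\tfrac13K_6,\qquad h(J)=-\tau J^2+\tfrac43J^3 .
$$

\begin{lemma}\label{reduction}
For a closed configuration, $\ell^1(\Sigma)$ is invariant under \eqref{limit}. Let $U^1=(z_\ell)_{\ell\in\Z}$ and $U^2=(z_{X_1+\ell})_{\ell\in\Z}$. Up to a global time dependent phase, the solutions of total mass $M$ are those of the \emph{reduced system} $i\dot z=\partial_{\bar z}\Hc$, where
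\begin{equation}\label{H}
\Hc=H_b(U^1)+H_b(U^2)+\sum_{k\ \mathrm{isolated}}\big((k^0)^2|z_k|^2+h(|z_k|^2)\big)+24\sum_R\operatorname{Re}z^R .
\end{equation}
\end{lemma}

\begin{proof}
Consider a resonant family with at most one entry outside $\Sigma$.

Suppose that its classes form a listed hexagon. Then it differs from the listed sextuple in at most two entries, by integers. The linear relation says that the two signed differences are opposite. The quadratic relation then says that they vanish, because the two classes are distinct. So we get the listed sextuple, whose coefficient in the Hamiltonian is $36/3=12$.

Otherwise the classes match in pairs; this is automatic for quadruples. For each class $x$, let $d_x$ be the signed sum of the integers $k^0$ in this class. The family is resonant if and only if $\sum d_x=0$ and $\sum d_xx=0$. Now $d_x$ can be non-zero only for the two blocks and for the class of the outside entry. These three points are affinely independent, so all the $d_x$ vanish, and no entry is outside $\Sigma$. This proves the invariance.

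It also shows that the paired terms add up to $\frac\alpha2\mathbb E|W|^4+\frac13\mathbb E|W|^6$. Here $W$ is a sum of independent rotation invariant random variables, one for each class, obtained by evaluating the corresponding function at a random point with a random phase. The cumulants $m,K_4,K_6$ of such variables are additive. Denoting by $\mathcal M$ the total mass, we get
$$
\Big(\frac\alpha2+3\mathcal M\Big)\sum K_4+\frac13\sum K_6+\alpha\mathcal M^2+2\mathcal M^3 .
$$
For a single mode of action $J$ we have $K_4=-J^2$ and $K_6=4J^3$. Freezing $\mathcal M=M$ only changes the global phase.
\end{proof}

From now on we study \eqref{H}, with $\tau$ fixed, at any total mass less than $M+1$. This system conserves the mass, is gauge invariant, and is reversed by $z\mapsto\bar z$.

\subsection{The dynamics of a block}\label{sec:block}
Let $\Phi_t$ be the flow of $H_b$. Since $\|U\|_{L^4}^4\le m^{1/2}\|U\|_{L^6}^3$, there is $C_0$ such that, for $m\le M+1$,
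$$
H_b\ge\|U_x\|_{L^2}^2-C_0m,\qquad\sum_\ell\bar U_\ell\,\partial_{\bar U_\ell}H_b=\|U_x\|_{L^2}^2+2\tau K_4+K_6\ge-C_0m .
$$
Fix a trigonometric polynomial $v$ with $m(v)<M$, and a small number $\sigma>0$. We set
$$
F=H_b+C_1m,\qquad\Ec=\{U\in H^1\mid m(U)\le M+1,\ F(U)\le F(v)+1\},
$$
where $C_1>C_0$ is so large that
\begin{equation}\label{massbound}
m\le m(v)+\sigma/2\quad\text{on }\Ec .
\end{equation}
The set $\Ec$ is invariant under $\Phi_t$ and compact in $\ell^1$. On $\Ec$, the function $F$ is non-negative and lower semicontinuous. The functions $\Gamma_\ell=\partial_{\bar U_\ell}F$ are continuous on $\ell^1$, and $0$ is their only common zero in $\Ec$.

We choose a ball of $\ell^1$, centered at $0$, which contains the $1$-neighborhood of $\Ec$. In all nonlinear terms we replace $U$ by its radial retraction on this ball. Then $\Phi_t$ is globally defined and $e^{\Lambda|t|}$-Lipschitz for some $\Lambda$. The orbits that we construct stay inside the ball.

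\section{A class of resonant configurations}\label{sec:class}

Isolated modes are of two kinds. The \emph{silent} modes, which are the bursts and the nodes defined below, are almost zero most of the time. All the others are called \emph{wheels} and never vanish.

An \emph{engine} is a hexagon $(b_1,b_2,p_1;p_2,p_3,p_4)$. The $b_i$ are its \emph{bursts}. The wheels $p_i$ are its \emph{pumps}, and they belong to no other hexagon. Any other hexagon containing one of the bursts has $b_1,b_2$ as opposite vertices. Such a hexagon is a \emph{gear} if its four other vertices are wheels, and we then write $R=e_{b_1}-e_{b_2}+Y$. We use two kinds of \emph{devices}.

$\bullet$ A \emph{valve} is an engine with four gears $Y_1,\dots,Y_4$ which have no wheel in common.

$\bullet$ An \emph{absorber} consists of three engines, each with two gears, and of a forest of height $P$ attached to one block. Each tree starts with a \emph{root} hexagon, whose monomial is $\bar U_\ell c'c''$ times three wheels; $c'$ and $c''$ are \emph{nodes} of height $P$. A node $c$ of height $j\ge2$ is fed by three hexagons, with monomials $\bar c\,c'c''$ times three wheels; each of them has its own pair $c',c''$ of nodes of height $j-1$. A node $c$ of height $1$ is fed by three hexagons, one for each engine, with monomials $\bar c\,b_1\bar b_2$ times three wheels. No wheel belongs to two hexagons of the absorber.

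Let $\Xc$ be a set of wheels which are not pumps. A \emph{gearbox} of length $n$ on $\Xc$ is the following family of valves.
\begin{itemize}
\item For each $x\in\Xc$ there are two valves whose first gear contains $x$. There is also one \emph{parity valve}. These are the \emph{primary valves}. The wheels of their gears, apart from those of $\Xc$, are distinct and are called \emph{primary wheels}.
\item There are two more wheels, the \emph{hubs}. One has even $k^0$ and the other has odd $k^0$.
\item For each primary wheel there are three \emph{chains} of $n$ stages, with two valves per stage. Gears $3$ and $4$ of these valves, the \emph{buffers}, have wheels which belong to no other hexagon.
\end{itemize}

A \emph{side} consists of a block, an absorber attached to it, a wheel called the \emph{dump}, a wheel called the \emph{store}, and a gearbox. The set $\Xc$ of this gearbox is made of the dump, the store, and the wheels of the absorber other than pumps.

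\begin{proposition}\label{config}
Fix the heights, the root indices $\ell$ and the lengths in any way. There is a closed configuration made of two sides, which share only the store, and of one \emph{spectator} wheel which belongs to no hexagon. It has the following properties.
\begin{itemize}
\item[(i)] Gear $4$ of each primary valve has defect $8$. Gear $1$ of each parity valve has defect $2$. All other defects vanish.
\item[(ii)] The sum of the coefficients of $Y$ over the wheels with odd $k^0$ is $2$ for gear $1$ of a parity valve. It is $0$ for all other gears of primary valves.
\item[(iii)] Each chain carries vectors $T_0,\dots,T_n$. The two vectors $Y_1-Y_2$ of its stage $j$ add up to $2T_{j-1}-T_j$. The vector $T_n$ is supported on four \emph{terminal} wheels, which occur only in the last stage and at most two in each gear.
\item[(iv)] If $x$ is a primary wheel and $y$ is the hub of the same parity, the three chains of $x$ satisfy $T_0+T_0'-T_0''=2(e_x-e_y)$. The gears of the chains contain no wheel of $\Xc$.
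\end{itemize}
\end{proposition}

The proof is given in Appendix \ref{app:config}. In the frame $e^{i(k^0)^2t}z_k$, the integers $k^0$ of the isolated modes appear only through the defects. So the estimates below do not depend on the actual frequencies.

\section{Invariant manifolds and transitions}

\subsection{The homoclinic orbit of an engine}
For an engine we set $\rho=\frac12(|b_1|^2+|b_2|^2)$. The quantities $\eta_1=|p_1|^2-\rho$ and $\eta_i=|p_i|^2+\rho$, $i=2,3,4$, are first integrals of \eqref{H}. Consider the engine alone, with $|b_1|=|b_2|$. Up to a constant its Hamiltonian is
$$
c_1\rho+c_2\rho^2+24\rho\sqrt{\Pi(\rho)}\cos\psi,\qquad\Pi(\rho)=(\eta_1+\rho)\prod_{i=2}^4(\eta_i-\rho),
$$
where $\psi=\arg z^R$, $c_1=h'(\eta_1)-\sum_{i\ge2}h'(\eta_i)$ and $c_2=-6\tau+4\sum_i\eta_i$. On the zero level,
\begin{equation}\label{rho}
\dot\rho^2=\rho^2q(\rho),\qquad q=576\,\Pi-(c_1+c_2\rho)^2 .
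\end{equation}
If $q(0)>0$ and $q'<0$ on $[0,\infty)$, this equation has a positive even solution $\rho(t)$ which decays exponentially. If moreover $\Pi(\rho(0))>0$, it defines a homoclinic orbit, along which $b_1\bar b_2$ is a constant multiple of $\rho(t)$ in the rotating frame. We write $\hat f(\nu)=\int f(t)e^{-i\nu t}\dd t$. The function $\hat\rho$ is real, even and analytic, and $\hat\rho(0)>0$.

\begin{lemma}\label{engine}
Given finitely many real numbers, there are arbitrarily small $\eta_i>0$ for which this homoclinic orbit exists and $\hat\rho$ vanishes at none of these numbers.
\end{lemma}

\begin{proof}
Take $\eta_2=\eta_3=\eta_4=a$ small, and $\eta_1=3a+O(a^2)$ such that $c_1=0$. Then $q(0)>0$, $q'(0)<0$, $q''<0$ on $[0,\infty)$, and $\rho(0)=O(a^2)$. So the orbit exists for $\eta$ in an open set.

The quartics with leading coefficient $-576$, with $q(0)>0$ and with $q'<0$ on $[0,\infty)$ form a convex open set. For fixed $\nu$, $\hat\rho(\nu)$ is an analytic function of $q$ on this set, because the decay of $\rho$ is locally uniform for complex coefficients. It is not identically zero. Indeed, for $q=576(A^4-A^3\rho-\rho^4)$ we have $\rho(t)=A\rho_1(A^2t)$ with $\rho_1$ fixed, so $\hat\rho(\nu)>0$ for large $A$.

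It remains to see that the Jacobian of the polynomial map $\eta\mapsto q=-576\rho^4+\sum_{j\le3}q_j\rho^j$ is not identically zero. We use as variables $\eta_1$ and the elementary symmetric functions $s_1,s_2,s_3$ of $\eta_2,\eta_3,\eta_4$. At the origin,
\begin{gather*}
\dd c_1=2\tau(\dd s_1-\dd\eta_1)+8\,\dd s_2,\qquad\dd q_3=576(\dd s_1-\dd\eta_1),\\
\dd q_2=48\tau(\dd\eta_1+\dd s_1)-576\,\dd s_2,\qquad\dd q_1=576\,\dd s_3+12\tau\,\dd c_1 .
\end{gather*}
So the level set of $(q_1,q_2,q_3)$ is a smooth curve, with tangent vector $(1,1,\tau/6,-\tau^2/36)$. Along this curve $q_0=576\eta_1s_3-c_1^2\sim-(16+\frac{16}9)\tau^2\eta_1^2$, which is not constant.
\end{proof}

Let $\chi=\arg(\bar p_1p_2p_3p_4)$. In the variables $(b_1,e^{i\chi}\bar b_2)$, the linearization of an engine at $b=0$ has constant coefficients. Its eigenvalues are $\mp\lambda+i\varpi$, with $\lambda=\frac12\sqrt{q(0)}$ and $\varpi\in\R$. We denote by $\xi\in\C$ and $\zeta\in\C$ the stable and unstable components of these variables.

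\subsection{Passage near the silent states}
We describe each wheel by its action $J_k$ and its angle $\theta_k$; for the pumps we use the $\eta_i$ as actions. Every hexagon contains at least two silent modes, all from the same device. Hence the silent modes of any device can be set to zero consistently. When they all vanish we get the \emph{free orbits}
$$
y(t)=\big(\Phi_tU,\ J,\ \theta_k-((k^0)^2+h'(J_k))t\big).
$$

The \emph{strength} $\gamma$ of a gear is the product of the amplitudes $\sqrt{J_k}$ of its four wheels. The gear is \emph{$\kappa$-weak} if $\gamma\le\kappa$ and $\gamma\le\kappa J_k$ for each of these wheels.

In an absorber, the three engines are identical, and we require
\begin{equation}\label{height}
\lambda a_P>4\Lambda,\qquad\text{where }a_j=(3/2)^j .
\end{equation}
Each hexagon of the forest has one wheel of fixed action and two wheels whose actions are of order $\eps^2$. We divide the nodes of height $j$ by $A_j$, where $A_0=1$ and $A_j=\eps^2A_{j-1}^2$. With $\kappa$-weak gears, the equations of the silent modes of a device then read
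\begin{equation}\label{silent}
\begin{aligned}
\dot\xi&=(-\lambda+i\varpi)\xi+O\big((\kappa+|b|^2+\eps|c|)|b|\big),\\
\dot\zeta&=(\lambda+i\varpi)\zeta+O\big((\kappa+|b|^2+\eps|c|)|b|\big),\\
i\dot c&=(k^0)^2c+\textstyle\sum O(|c'c''|)+O(\eps|c|^3)+O(\eps|c^{\uparrow}c^*|).
\end{aligned}
\end{equation}
In the last line the sum runs over the three pairs which feed $c$; at height $1$ these are pairs of bursts. The node $c^*$ is the one paired with $c$, and $c^\uparrow$ is the mode that this pair feeds. At height $P$, $c^\uparrow$ is the bounded quantity $U_\ell$.

The block is forced on the root modes by terms $O(\eps^2A_P^2|c'c''|)$. For a wheel other than a pump, $\dot J_k/J_k$ and $\dot\theta_k+(k^0)^2+h'(J_k)$ are sums of terms at least quadratic in the silent modes of one device, with coefficients $O(\kappa)$ or $O(\eps)$. For a pump they are $0$ and $O(|b|^2)$. All these terms obey the corresponding Lipschitz bounds.

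We give each device $D$ a radius $\delta_D$. On an interval $[0,T]$, $T\le\infty$, we declare it \emph{active} or \emph{idle}, and we set respectively
$$
w_D(t)=\delta_De^{-\lambda\min(t,T-t)/2}\qquad\text{or}\qquad w_D(t)=\delta_De^{-\lambda t/2}.
$$
The \emph{weight} of $\xi$ and $\zeta$ is $w_D$, and the weight of a node of height $j$ is $w_D^{a_j}$.

\begin{lemma}\label{local}
Assume that the parameters $\kappa,\eps,\delta_D$ of each device are below a threshold, which depends only on $M$ and on the other data of this device and of its block, and that $\sum\delta_D\le1$. We consider solutions whose silent modes are bounded by their weights, and boundary values bounded by half the weights.

{\rm(a)} On $[0,\infty)$ there is exactly one solution with given $(U,J,\theta,\xi)(0)$. This defines a continuous \emph{stable graph} $(\zeta,c)=G(U,J,\theta,\xi)$. On this graph $|\zeta|\le|\xi|/3$ for each engine, and the nodes of height $j$ are $O(|\xi|^{4a_j/3})$, where $\xi$ refers to their absorber.

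Each such solution is asymptotic to a free orbit $y$, with an error which is $o(e^{-\Lambda t})$ on $U$ and exponentially small on the wheels. Conversely, $y$ and $\xi(0)$ can be prescribed, and they determine the solution continuously. The analogous statement on $(-\infty,0]$ defines the \emph{unstable solutions}.

{\rm(b)} Let $T<\infty$ and let $y$ be a free orbit. There is exactly one solution on $[0,T]$ such that $(U,J,\theta)(T/2)=y(T/2)$, with prescribed $\xi(0)$ and $\zeta(T)$, with $c(T/2)=0$ for the active devices, and with prescribed $c(T)$ for the idle ones. It depends continuously on these data.

{\rm(c)} As $T\to\infty$, this solution is uniformly $o(1)$-close, on $[0,T/2]$, to the stable solution with data $(y,\xi(0))$. On $[T/2,T]$ it is uniformly $o(1)$-close to the unstable solution with data $(y,\zeta(T))$. The convergence is uniform in the data.
\end{lemma}

The proof is given in Appendix \ref{app:local}.

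\subsection{The transition lemma}
We now work with a single side. Choose a device and set the silent modes of all the others to zero. Fix the angles of the pumps, and let the homoclinic orbit of each engine of the device reach its peak at $t=0$. Choose $t_0,t_1$ so large that $|\zeta(-t_0)|$ and $|\xi(t_1)|$ are less than $\delta_D/4$ on this orbit.

The \emph{excursion} based at $(U_*,J,\theta)$ is the following broken orbit. Take the unstable solution which has this value of $\zeta(-t_0)$ and which is asymptotic to the free orbit passing through $(U_*,J,\theta)$ at $t=0$. Follow it up to time $t_1$. There, replace $(\zeta,c)$ by $G(U,J,\theta,\xi)$, and continue. The jump $(\zeta,c)-G$ is the \emph{mismatch}. We denote by $J^+$ the actions at $t=+\infty$.

If the block satisfies $i\dot U_\ell=\partial_{\bar U_\ell}H_b+\phi_\ell$, we put
\begin{equation}\label{DF}
\Delta F=2\int_\R\operatorname{Im}\sum_\ell\overline{\Gamma_\ell(U(t))}\,\phi_\ell(t)\,\dd t .
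\end{equation}
The sum is finite. The forcing preserves $H^1$, and for $U\in H^1$ the integrand is $\frac12\frac{\dd}{\dd t}F(U)$. We take $\eps$ so small that the total variation of $F$ is less than $1/8$ along any excursion and along any solution given by Lemma \ref{local}.

Let the angles of the wheels other than pumps depend continuously on a parameter in a box $\mathcal B\subset\R^p$. Let $\mm:\mathcal B\to\R^p$ be the mismatch, possibly completed by continuous functions of $J^+$. We say that this family of excursions is \emph{essential} if $\mm$ does not vanish on $\partial\mathcal B$ and has non-zero degree. This property is stable under small changes of $(U_*,J)$.

Let $\Oc$ be an open set of initial data of total mass less than $M+1$. We say that $(U,J)$, with $U\in H^1$, is \emph{reachable} if some solution starting in $\Oc$ stays strictly inside the cut-off ball, enters the stable graph, and is asymptotic to a free orbit through $(U,J,\theta)$ for some $\theta$. By Lemma \ref{local}(a), $(U,J')$ is then reachable for all $J'$ close to $J$.

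\begin{lemma}\label{transition}
Let $(U,J)$ be reachable with $F(U)\le F(v)+\frac12$, and let $U_*$ be an $\omega$-limit point of $U$ for $\Phi_t$. Consider an essential family based at $(U_*,J)$. Then there are a zero of $\mm$ and reachable states $(U_n,J_n)$ such that, for the excursion at this zero,
$$
J_n\to J^+,\qquad\limsup F(U_n)\le F(U)+\Delta F,
$$
and $m(U_n)+\sum_k(J_n)_k\to m(U)+\sum_kJ_k$.
\end{lemma}

\begin{proof}
Shift time so that the solution coming from $\Oc$ is on the stable graph at $t=0$, with stable component $\xi^0$. Choose $T_n\to\infty$ such that the block of its free orbit tends to $U_*$ at the times $T_n+t_0$.

The function $h'$ is strictly monotone on one side of each $J_k$. So there are actions $J^{(n)}(\pi)$, continuous in $\pi\in\mathcal B$ and tending uniformly to $J$, for which the free angles at time $T_n+t_0$ are those prescribed by $\pi$. We apply Lemma \ref{local}(b) on $[0,T_n]$ to this free orbit, with $\xi(0)=\xi^0$. The chosen device is active, and its $\zeta(T_n)$ is the value used for the excursions. The other devices are idle. Their values $(\zeta,c)(T_n)$, divided by the weights, form a second parameter $\pi'$, in a polydisc $\mathcal B'$ of radius $1/2$.

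By Lemma \ref{local}(a) and (c), these solutions converge at $t=0$ to the original one. Hence they come from $\Oc$ for large $n$. Follow them up to $T_n'=T_n+t_0+t_1$. The mismatch of the active device, completed as in $\mm$, tends to $\mm(\pi)$ uniformly on $\mathcal B\times\mathcal B'$.

Consider now the mismatch of the idle devices, divided by the weights at $T_n$. We deform it into $\pi'$, first by scaling $G$ to zero, then by moving the time from $T_n'$ back to $T_n$. We claim that it does not vanish when $\pi'\in\partial\mathcal B'$.
\begin{itemize}
\item If some $|\zeta(T_n)|$ is half its weight, then $|\zeta|\ge|\xi|/2$ for this engine. By \eqref{silent} this cone is invariant, and $\zeta$ grows in it. But the corresponding component of $G$ is at most $|\xi|/3$.
\item Otherwise some node is half its weight. On $[T_n,T_n']$ the normalized nodes satisfy a homogeneous linear system, up to $o(1)$, because $2a_{j-1}>a_j$. So the vector that they form stays away from $0$, whereas the normalized node components of $G$ are $o(1)$.
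\end{itemize}
The total map therefore has non-zero degree on $\mathcal B\times\mathcal B'$. At one of its zeros the solution is on the stable graph at time $T_n'$. Along a subsequence, the corresponding parameters $\pi_n$ converge to a zero of $\mm$.

At time $T_n/2$ the block is exactly on the free orbit of $U$, so $F=F(U)$ there. By our choice of $\eps$ the block stays in $\Ec$, and the cut-off is never used. By dominated convergence, the variation of $F$ on $[T_n/2,\infty)$ tends to \eqref{DF}. The new asymptotic block is $U_n=\lim_{t\to\infty}\Phi_{-t}U(t)$. We conclude by the lower semicontinuity of $F$ and the conservation of mass.
\end{proof}

It is convenient to pass to the closure. For $E\le F(v)$, we say that $(J,m,E)$ is \emph{attainable} if there are reachable states $(U_n,J_n)$ with $J_n\to J$, $m(U_n)\to m$ and $\limsup F(U_n)\le E$.

\section{Transfers of mass}

\subsection{Valves}
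The \emph{detuning} of a gear is $\nu=\mathrm{defect}+\sum_kY_kh'(J_k)$. We set $\Hc_0(J)=\sum_k((k^0)^2J_k+h(J_k))$, the sum being over the wheels. If $\sum f_i=0$, the derivative of $\Hc_0$ in the direction $\sum f_iY_i$ is $\sum f_i\nu_i$.

\begin{lemma}\label{valve}
Given an engine and $c>0$, the following holds for small $\kappa$. Suppose that the gears of a valve with this engine are $\kappa$-weak, with $\gamma_i\le\kappa|\nu_3-\nu_4|$ and $|\hat\rho(\nu_i)|\ge c$. Let $f^*\in\R^4$ and $J'=J+\sum f_i^*Y_i$ satisfy
$$
|f_i^*|\le c\gamma_i,\qquad\sum f_i^*=0,\qquad\Hc_0(J')=\Hc_0(J).
$$
Then there is an essential family whose zeros all satisfy $J^+=J'$. In particular, if $(J,m,E)$ is attainable, so is $(J',m,E)$. An essential family also exists for an engine with only the gears $3$ and $4$, and $f^*=0$.
\end{lemma}

\begin{proof}
Along an excursion, $J^+=J+\sum f_iY_i$ with $f_i=-24\int\operatorname{Im}z^{R_i}\dd t$. As $\kappa\to0$, the engine follows its homoclinic orbit, and the relative deviation of the wheels from their free motion tends to zero locally uniformly. Therefore
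$$
f_i=-24\gamma_i\big(\hat\rho(\nu_i)\sin\varphi_i+o(1)\big),
$$
where $\varphi_i$ is $Y_i\cdot\theta$ plus a constant. The gears have no wheel in common, so we can take $\varphi\in[-\frac\pi2,\frac\pi2]^4$ as parameter. The function $f_i-f_i^*$ has opposite signs on the faces $\varphi_i=\pm\frac\pi2$. So $f-f^*$ has degree $\pm1$.

We complete the mismatch by $f_1-f_1^*$ and $f_2-f_2^*$. Let $Q=|b_1|^2-|b_2|^2$. Up to sign, the jumps of $Q$ and of $\Hc$ at time $t_1$ are exactly $2\sum f_i$ and $\Hc_0(J^+)-\Hc_0(J)$.

The form $Q$ and the quadratic part of the Hamiltonian of the engine are invariant under its linearized flow and under the rotations of $(\xi,\zeta)$. So both have the form $\operatorname{Re}(a\xi\bar\zeta)$, and they are not proportional. For $t_1$ large and $\kappa$ small, the differential of $\zeta\mapsto(Q,\Hc)$ is thus invertible, and so is its average along the jump. The mismatch is therefore an invertible matrix applied to these two jumps. In the same way,
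$$
\Big(f_1-f_1^*,\ f_2-f_2^*,\ \sum f_i,\ \Hc_0(J^+)-\Hc_0(J)\Big)=B\,(f-f^*),
$$
with $|\det B|=|\nu_3-\nu_4|+O(\sum\gamma_i)\ne0$. Hence $\mm=A(\varphi)(f-f^*)$, with $A$ continuous and invertible. The family is essential, and $f=f^*$ at its zeros. The proof is the same with two gears.

The block is not forced during these excursions. The statement on attainability follows by applying Lemma \ref{transition} along a sequence which defines $(J,m,E)$.
\end{proof}

\subsection{The gearbox}

\begin{proposition}\label{gearbox}
Let $I_x\subset(0,\infty)$, $x\in\Xc$, be compact intervals on which Lemma \ref{local} applies to the absorber, and let $\mathcal L,\delta_1>0$. One can choose the length of the gearbox and its initial actions so that the following holds.

The vector $(J_x)_{x\in\Xc}$ can be moved along any segment of $\prod I_x$ on which $\sum J_x$ is constant, while preserving attainability with the same $m$ and $E$. This can be repeated, for segments which need not be consecutive, as long as their total length is at most $\mathcal L$. The amplitudes of the wheels of the gearbox outside $\Xc$ always add up to less than $\delta_1$.
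\end{proposition}

\begin{proof}
We use Lemma \ref{valve} with fluxes $(f,-f,f',-f')$. We choose $f$, and the condition on $\Hc_0$ determines $f'$. It gives $|f'|\le|f|\sup|\nu_1-\nu_2|/\inf|\nu_3-\nu_4|$.

Give the action $\eps_1^2$ to the primary wheels, to the hubs, and to the non-terminal wheels of gears $1$ and $2$ in the chains. We call these wheels \emph{light}; $\eps_1$ is chosen last. Up to $O(\eps_1^2)$, the detunings of a primary valve at $x$ are $(\pm h'(J_x),0,0,8)$, and those of the parity valve are $(2,0,0,8)$. By Lemma \ref{engine} we choose small primary engines with $\hat\rho(2)\hat\rho(8)\ne0$. For the first engine at $x$, the function $\hat\rho\circ h'$ has finitely many zeros in $I_x$, and we choose the second engine so as to avoid them. So, for small $\eps_1$, Lemma \ref{valve} applies at every point of $I_x$ to one of the two valves.

Let $(d_x)$ be a small displacement with $\sum d_x=0$. We realize it in three steps.
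\begin{enumerate}
\item For each $x$, a primary valve changes $J_x$ by $d_x$. This displaces the actions of the primary wheels by a vector with zero sum.
\item By Proposition \ref{config}(ii), one use of the parity valve makes the sums over the even and over the odd primary wheels both vanish. The displacement is now a combination of the vectors $e_x-e_y$ of Proposition \ref{config}(iv).
\item We cancel it with the chains, using
$$
T_0=2^{-n}T_n+\sum_{j=1}^n2^{-j}(2T_{j-1}-T_j).
$$
\end{enumerate}
After these steps all light actions are again exactly $\eps_1^2$. Outside $\Xc$, only terminal wheels and buffers have moved. The flux $f$ at stage $j$ is at most $C2^{-j}|d|$, where $C$ does not depend on $n$ or $\eps_1$.

We now fix the constants. The number of chains is known. For their last stages we choose small engines, then a much smaller terminal action, and buffer actions of order $\beta$ with $|\nu_3-\nu_4|$ of order $\beta$. For small $\beta$ the buffers, whose strengths are $O(\beta^2)$, meet the conditions of Lemma \ref{valve}. All the detunings are close to $0$, where $\hat\rho>0$. Over the whole process, the terminal wheels and these buffers move by $O(2^{-n}\mathcal L)$. We choose $n$ so large that this is negligible.

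Next we choose small engines and buffers for the other stages, in the same way. There $\nu_1-\nu_2=O(\eps_1^2)$, so these buffers move by $O(\eps_1^2\mathcal L)$. Finally we take $\eps_1$ so small that this is negligible too, and that the gears containing light wheels are as weak as required. For a gear with two terminal and two light wheels, the largest ratio $\gamma/J_k$ is of the order of the terminal action, which was chosen small.

All the hypotheses of Lemmas \ref{local} and \ref{valve} now hold uniformly. It remains to cut each segment into small enough displacements.
\end{proof}

\subsection{The absorber}

\begin{proposition}\label{absorber}
Let $r,\delta_1>0$. There are $c_*>0$, an absorber, and \emph{base actions} for its wheels, with amplitudes adding up to less than $\delta_1$, such that the following holds whatever the gearbox.

Let $(J,m,E)$ be attainable, with $m\ge r$ and with the absorber at its base actions. Then some $(J^+,m^+,E-c_*)$ with the same total mass is attainable. Only the wheels of the absorber other than pumps have moved, by a factor between $1/2$ and $2$.
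\end{proposition}

\begin{proof}
The set $\Kc=\Ec\cap\{m\ge r/2\}$ is compact and invariant. So there is $L$ such that the $\Gamma_\ell$, $|\ell|\le L$, have no common zero on $\Kc$. We take two trees for each $|\ell|\le L$. We choose a small engine, and then $P$ satisfying \eqref{height}. The number of wheels is now known, so all the later choices can be made small enough for the bound $\delta_1$.

\medskip\noindent{\bf First step: the pulse.}
Consider the limit $\kappa=\eps=0$, in the rotating frame. The engines follow their homoclinic orbit, and a node satisfies
$$
i\dot c=\sum_{i=1}^3\mu_ie^{i(\varphi_i-\nu_it)}c_i'c_i'',
$$
where $c_i'c_i''=\rho$ at height $1$. Here $\nu_i=\pm h'(J_k)$, where $k$ is the fixed wheel of the hexagon, so $\nu_i$ can be chosen freely in a small interval. The numbers $\mu_i>0$ and $\varphi_i$ are then arbitrary, thanks to the other two wheels. The mismatch of $c$ is $-i$ times the integral over $\R$ of the right-hand side.

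We define reference values by induction on the height, starting from $g_0=\rho$. Suppose that all the pairs which feed the height $j$ have the same product $g_{j-1}\not\equiv0$, which decays exponentially. Then $\hat g_{j-1}$ is analytic and not identically zero. Choose distinct $\nu_i$ with $\hat g_{j-1}(\nu_i)\ne0$. Choose $\mu_i$ and $\varphi_i$ so that the three numbers $\mu_ie^{i\varphi_i}\hat g_{j-1}(\nu_i)$ are the cube roots of unity. The mismatch vanishes, so $c$ decays exponentially at both ends. Moreover $c\not\equiv0$, since the $\nu_i$ are distinct. We set $g_j=c^2$.

As parameters we use the phases $\varphi_1,\varphi_2$ of every node. At the reference values, the differential of the node mismatch is block triangular with respect to the height. Its diagonal blocks are invertible, because two cube roots of unity are independent over $\R$. So the node mismatch has degree $\pm1$ on every small box around the reference values.

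\medskip\noindent{\bf Second step: the effect on the block.}
A root with index $\ell$, detuning $\nu$ and phase $\varphi$ produces a forcing $\phi_\ell$ which, divided by $\eps^2A_P^2$, tends to a positive multiple of $e^{i\varphi-i(\ell^2+\nu)t}g_P(t)$. We give the two roots of index $\ell$ detunings $\nu',\nu''$ such that $\hat g_P(\cdot+\nu')$ and $\hat g_P(\cdot+\nu'')$ have no common real zero. This is possible because the zeros of $\hat g_P$ are countable. Define
$$
I_{\ell,\nu}(U)=\int_\R\overline{\Gamma_\ell(\Phi_tU)}\,e^{-i(\ell^2+\nu)t}g_P(t)\,\dd t,\qquad I=\sum_{|\ell|\le L}\big(|I_{\ell,\nu'}|+|I_{\ell,\nu''}|\big).
$$

We use Wiener's theorem \cite[Theorem 9.4]{Rud91}: if the Fourier transforms of a family in $L^1(\R)$ have no common zero, its translates span a dense subspace. So if $I$ vanished along an orbit in $\Kc$, all the $\Gamma_\ell$, $|\ell|\le L$, would vanish along it, which is false. Since $I$ is continuous and $\Kc$ is compact, there is $c_0>0$ such that every orbit in $\Kc$ meets $\{I\ge c_0\}$.

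In particular every $U\in\Kc$ has an $\omega$-limit point $U_*$ with $I(U_*)\ge c_0$. We choose the phase of each root so that $e^{i\varphi}I_{\ell,\nu}(U_*)=-i|I_{\ell,\nu}(U_*)|$. By \eqref{DF}, the limit of $\Delta F/(\eps^2A_P^2)$ at the reference values is then negative, uniformly in $U_*$. We fix the box of the first step so small that this remains true on it.

\medskip\noindent{\bf Third step: the degree.}
We give the two gears of each engine actions of order $\beta$, with detunings which differ by an amount of order $\beta$. We add their phases to the parameters. For $\eps=0$, the engines and their gears do not feel the forest. So for small $\beta$ the mismatch of each engine depends only on its own two phases, and has non-zero degree by Lemma \ref{valve}. For small $\beta$, the node mismatch is also uniformly close to that of the first step. The family is therefore essential, and $\Delta F/(\eps^2A_P^2)$ is still uniformly negative.

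Both properties persist for small $\eps>0$, uniformly in $U_*$ and in the root phases. They also persist for actions close enough to the base actions. We fix such an $\eps$. The relative changes of the actions are $O(\beta+\eps)$. None of these choices involves the gearbox, whose silent modes vanish along the excursion. We conclude by applying Lemma \ref{transition} along a sequence which defines $(J,m,E)$.
\end{proof}

\section{Proof of the main theorem and dynamical consequences}\label{sec:proof}

\subsection{Emptying a block}\label{sec:empty}
Let $v$ and $\sigma$ be as in Section \ref{sec:block}, with $m(v)=M_0$. Let $\delta_1>0$ be small. Since $\Ec$ is compact, we can choose $r\le\sigma/4$ such that
\begin{equation}\label{small}
U\in\Ec,\quad m(U)<r\quad\Longrightarrow\quad\|U\|<\delta_1 .
\end{equation}
Take the absorber of Proposition \ref{absorber}. Then take the gearbox of Proposition \ref{gearbox} with $\mathcal L=2F(v)/c_*+4$. The intervals are $[\sigma/4,M+1]$ for the store, $[\sigma/2,2\sigma]$ for the dump, and $[J_x/2,2J_x]$ for a wheel of base action $J_x$.

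Consider the state in which the block is $v$, the silent modes vanish, the store and the dump have action $\sigma$, and the other wheels have their initial actions. Let $\Oc$ be any small neighborhood of it. This state gives an attainable triple with $m=M_0$ and $E=F(v)$.

As long as $m\ge r$, we apply Proposition \ref{absorber}. We then bring the absorber back to its base actions by Proposition \ref{gearbox}, the balance being taken from the store. The action of the store becomes $\sigma+M_0-m$, which is at least $\sigma/2$ by \eqref{massbound}. Since $F\ge0$, we get $m<r$ after at most $F(v)/c_*$ rounds. A last exchange with the dump gives the following conclusion.

\medskip
\emph{For every $\varsigma$ with $|\varsigma-\sigma-M_0|\le r$, there are reachable states with $U\in\Ec$, with $m(U)<r$, and with the action of the store arbitrarily close to $\varsigma$. The amplitudes of the other wheels add up to $O(\delta_1+\sqrt\sigma)$.}

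\subsection{Proof of Theorem \ref{main}}
Choose trigonometric polynomials $v^0,v^1$, within $\delta/4$ of $u^0,u^1$, with the same mass $M_0\in(M-\delta^2/32,M)$. We perform the previous construction on the first side for $v^0$. We perform it on the second side for the polynomial whose coefficients are the conjugates of those of $v^1$, and we reverse time there. We use the same $\sigma$, $\delta_1$ and $r$ on both sides, and we take $\sigma$, $\delta_1$ and the sets $\Oc$ very small compared with $\delta$ and $M-M_0$. Proposition \ref{config} provides the frequencies.

On the second side we get a solution $z^2$ which ends with its block close to $v^1$, and which is an unstable solution near $t=-\infty$. We take the asymptotic action of its store within $r/2$ of $\sigma+M_0$. Reachability is open in $J$, so this action can be varied in a small interval. On the first side we can then choose a solution $z^1$ which starts with its block close to $v^0$, which enters the stable graph, and whose asymptotic store action lies in this interval. So we may assume that the two store actions are equal. We shift time so that $z^1$ is a stable solution on $[0,\infty)$ and $z^2$ is an unstable solution on $(-\infty,0]$, with radii as small as we wish.

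For large $T$, choose $\vartheta$ such that the asymptotic free orbits of $z^1$ and of $e^{i\vartheta}z^2(\cdot-T)$ give the same angle to the store. Together they define one free orbit of the whole configuration. We apply Lemma \ref{local}(b) to it with all the devices active. We take $\xi(0)$ from $z^1$ on the first side, $\zeta(T)$ from $e^{i\vartheta}z^2$ on the second side, and zero for the other boundary values.

By Lemma \ref{local}(c), near $t=0$ the solution is close to $z^1$ on the first side and to the free motion on the second side. Near $t=T$ the roles are exchanged. We extend it backward and forward by fixed times. At the initial time, $U^1$ is close to $v^0$. At the final time, $U^2$ is close to $e^{i\vartheta}v^1$. At both times all the other coordinates have total norm $O(\delta_1+\sqrt\sigma)$; for the other block this follows from \eqref{small}, since $\Ec$ and $m$ are invariant under $\Phi_t$.

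The total mass is close to $M_0$. We make it exactly $M$ by means of the spectator, whose amplitude is less than $\delta/4$. By Lemma \ref{reduction} we obtain a solution of \eqref{limit}, on an arbitrarily long interval that we rename $[0,T]$.

We now apply Lemma \ref{approx}. The mass of $v^N(0)$ tends to $M$, so we can take for $u^N(0)$ a trigonometric polynomial in $S_M$. The contribution of the second block to $v^N$ is
$$
e^{iNx-iN^2t}\,U^2(t,x-2Nt).
$$
By decreasing the final time by $O(1/N)$ we make $2Nt$ a multiple of $2\pi$. By decreasing it further by $O(1/N^2)$ we cancel the global phase. Both operations change the profile by $o(1)$ in $\ell^1$. This proves the theorem. \qed

\subsection{Proof of Theorem \ref{generic}}
Let $(B_i)$ be a countable basis of open sets of the complete metric space $S_M$. Let $\mathcal G_{i,j}$ be the set of data whose solution exists up to some time $t>j$ and satisfies $u(t)\in e^{iNx}B_i$ for some $N>j$. This set is open by local well-posedness, and it is dense by Theorem \ref{main}. The intersection of the $\mathcal G_{i,j}$ and of their images under time reversal is a dense $G_\delta$ set with the required property. The two listed consequences hold because $\ell^1$ is dense in $C(\T)$ and because $e^{iNx}v\rightharpoonup0$. \qed

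\subsection{Proof of Corollary \ref{cor}}
Given $u,u'\in S_M$, fix $v\in S_M$. Theorem \ref{main} gives a solution going from a neighborhood of $u$ to a neighborhood of $e^{iNx}v$. Conjugating the Fourier coefficients reverses time and commutes with the boosts. So, for a common $N$, there is also a solution going from a neighborhood of $e^{iNx}v$ to a neighborhood of $u'$. This is the first assertion. The states on both sides of the jump lie in a bounded set which does not depend on the accuracy, and the second assertion follows. \qed

\appendix

\section{Proof of Proposition \ref{config}}\label{app:config}

We regard the classes as points of a vector space, and ``resonance'' means a non-trivial resonance of classes. We enlarge $\Sc$ step by step, using new indeterminates, and we check each time that no unlisted resonance has five entries in $\Sc$.

\subsection*{Three geometric facts}
The two triples of a resonance have no common point, since otherwise the remaining pairs would coincide. They have the same centroid and the same covariance, and hence the same affine span. If the span is a plane, we normalize the covariance, and the triples become equilateral triangles inscribed in the same circle. This gives the first fact.

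\smallskip
{\bf (A)} \emph{Five entries of a resonance are either five distinct points of an ellipse, or collinear points of which at least three are distinct. If they are five vertices of a hexagon, the resonance is this hexagon.}

\smallskip
{\bf (B)} \emph{Suppose that an affine function takes values in $\{-1,0,1\}$ on five entries of a resonance, and is not constant on them. Then the resonance is a hexagon, and each of the three values is taken twice.}

\smallskip
The values of the function form two triples of numbers with equal sums and equal sums of squares. If these triples were different they would be disjoint, hence of the form $(x,x,y)$ and $(z,z,k)$. The two equations then give $3z=x+2y$, which is impossible for distinct $x,y,z\in\{-1,0,1\}$. So the two triples of values agree. The function is therefore not injective on the span, which must be a plane. A line meets the circle at most twice, so each triangle takes the three values. The two points with value $0$ are then antipodal, which proves (B). In particular, three points in arithmetic progression cannot supply five entries of a resonance.

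\smallskip
{\bf (C)} \emph{Let $x,y\in\Sc$, and suppose that their line contains no other point of $\Sc$. Adding a hexagon which has $x$ and $y$ as vertices, and which involves a new indeterminate, creates no other resonance.}

\smallskip
Indeed, suppose that one of the five entries is new. The span of the resonance meets the old space in a proper affine subspace. By (A), at least three of the entries (two in the collinear case) are distinct new points. So the span lies in the plane of the hexagon. This plane contains no point of $\Sc$ other than the six vertices, and we conclude by (A).

By (B), we can also add a new indeterminate, or the translate of a pair of points by a new indeterminate, without creating any resonance. New points always lie outside the old space. So a line or a plane spanned by old points never gains a point.

\subsection*{The forests}
We take the nodes and the bursts of the two absorbers as indeterminates. Together with $0$ and $X_1$ they are affinely independent; we call them \emph{base points}. Each hexagon of a forest is spanned by three base points. If $c',c''$ feed $c$, they are the two neighbors of $c$, and the center is $c'+c''-c$. At height $1$, the bursts $b_1,b_2$ are opposite and $c$ is a neighbor of $b_1$. In both cases, each of the three wheels has three non-zero barycentric coordinates.

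Consider five of these points on an ellipse, or three distinct ones on a line. Call a base point \emph{involved} if its barycentric coordinate is not identically zero on them. This coordinate then vanishes on at most two of the five points, or on at most one of the three. Hence, for any two involved base points, both coordinates are non-zero at one of the points, and so the two base points belong to a common hexagon.

Suppose that two base points other than bursts are involved. Then one of the points is a wheel of a hexagon spanned by some $c,c',c''$, and these three are involved. No fourth base point shares a hexagon with each of them. In the opposite case, at most one such base point and the bursts of one engine are involved. In both cases all the points are vertices of one listed hexagon. So no three points are collinear, and the set is closed by (A).

\subsection*{Engines and primary valves}
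By (C) we add the pumps and the gears of the absorbers. We add the store, the dumps and the spectator as indeterminates. For a primary valve at $x$ we add an indeterminate $b_1$, and then a hexagon with adjacent vertices $x,b_1$, whose center $o$ is a new indeterminate. We set $b_2=2o-b_1$. The other gears and the engine are added on the pair $b_1,b_2$, by (C). For a parity valve we start from two new indeterminates $b_1,b_2$. Then we add the hubs as indeterminates.

We also need the constant terms. We assign $0$ to the indeterminates, except for the odd hubs, which receive $1$. The block vertex of a root receives its index $\ell$. The other constants follow from the affine formulas which define the hexagons. All the centers have integer constants. So the constants are integers, the defects vanish, and opposite vertices have the same parity.

The gears with a non-zero defect are the exceptions. Such a gear has the classes
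$$
(o+\beta,\ o+a,\ o-a-\beta\,;\ o-\beta,\ o-a,\ o+a+\beta),
$$
where $o\pm\beta$ are the bursts and $a$ is an indeterminate. At the very end we substitute $a=(p-\frac12)\beta$, with $p$ an even integer, and we use the constants
$$
(0,\ p+1,\ p-1\,;\ 0,\ p,\ p).
$$
The cross terms in the sum of squares cancel, because $(p+1)(p-\frac12)-(p-1)(p+\frac12)=p$. The defect is $2$. With doubled constants the defect is $8$, and all the constants are even. This gives (i) and (ii).

\subsection*{The chains}
Let $x$ be a primary wheel and $y$ the hub of the same parity. Their line contains no third point. Put $(x_1,y_1)=(x,y)$, and let $(x_2,y_2)$ and $(x_3,y_3)$ be its translates by two new indeterminates. For $i<j$, set
$$
o=\tfrac12(x_i+y_j),\qquad g=x_i-o,\qquad v=x-y .
$$
The constant term of $o$ is an integer. We take $o$ as origin, and we write $E(a)=e_{o+a}-e_{o-a}$. Then
$$
T_0:=E(g)+E(v-g)=(e_{x_i}-e_{y_i})+(e_{x_j}-e_{y_j}),
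$$
and the pairs $(1,2)$, $(1,3)$, $(2,3)$ give (iv). At this point the following property holds.

\smallskip
{\bf (P)} \emph{The points of $\Sc$ in the plane spanned by $g$ and $v$ are $\pm g$, $\pm(g-v)$, and possibly $\pm(g-v/2)$.}

\smallskip
One stage consists in adding, for a new indeterminate $X$, the ten points $\pm X+A$, where $A=\{0,\pm v,\pm g\}$. The first valve has the bursts $\pm(X-g)$ and the gears
$$
Y_1=E(g)-E(X),\qquad Y_2=E(v-X)-E(v-g).
$$
The second valve has the bursts $\mp(X+g)$ and the gears
$$
Y_1=E(g)+E(X),\qquad Y_2=E(X+v)-E(v-g).
$$
The two vectors $Y_1-Y_2$ add up to $2T_0-T_1$, with $T_1=E(X+v)+E(v-X)$. This vector has the same form as $T_0$, with $g'=X+v$ and $v'=2v$, and (P) holds for $(g',v')$. So we can iterate, and we obtain (iii).

Let us check that a stage creates only these four hexagons. The coefficient of $X$ takes the values $0,\pm1$. If it is constant equal to $\pm1$ on a resonance, five entries lie in a translate of $A$. This is excluded by (A) and (B). If it is not constant, (B) gives a hexagon with center $o'$, with one edge $\pm d$ at each level $\pm1$, and with the vertices $o'\pm d$ at level $0$. One of the two edges has both ends in $\Sc$, so $d\in A-A$. One opposite pair at the levels $\pm1$ is in $\Sc$, so $o'$ lies in the plane of (P).

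Suppose that both points $o'\pm d$ are in $\Sc$. Comparing $2d$ with (P), we see that they are $\pm g$ or $\pm(g-v)$. Then $o'=0$ and, by symmetry, all six vertices are in $\Sc$. So in all cases both edges have their ends in $\Sc$. Up to sign, the direction and the midpoint of an edge of $A$ are
$$
(v,\tfrac v2),\quad(2v,0),\quad(g,\tfrac g2),\quad(2g,0),\quad(g-v,\tfrac{g+v}2),\quad(g+v,\tfrac{g-v}2),
$$
and $o'$ is either $0$ or plus or minus this midpoint. One of the points $o'\pm d$ is in $\Sc$, so its coordinate along $g$ is $\pm1$. This forces $o'=0$, and then $\pm d\in\{g,g-v\}$ by (P). Each of these two directions gives two hexagons, which are the four gears.

The line through a pair of bursts contains no other point. So we can add the engines and the buffers by (C).

\subsection*{Specialization}
The fact that the classes are distinct and form a closed configuration is expressed by the non-vanishing of finitely many polynomials in the indeterminates. After the substitutions $a=(p-\frac12)\beta$, with one independent $p$ for each exceptional gear, these remain non-zero polynomials in the $p$'s and in the other indeterminates. So we can choose even integers $p$ for which none of them vanishes identically. \qed

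\section{Proof of Lemma \ref{local}}\label{app:local}

We call \emph{fast weights} those obtained by replacing $\lambda/2$ with $3\lambda/4$. The first step below works for both kinds of weights. We write $\bar w_D$ for the weight that $D$ has when it is active, so that $w_D\le\bar w_D$.

\medskip\noindent{\bf First step: the boundary value problem.}
We take the silent modes as unknowns. They range over the continuous functions bounded by the weights, with the weighted supremum distance. Given these functions, we solve the equations for $(U,J,\theta)$ starting from $y(T/2)$. If $T=\infty$ we integrate from infinity.

The functions $\bar w_D$ grow exponentially away from $T/2$. By Gronwall's lemma and \eqref{height} for the block, and by one or two integrations for the wheels, we get
\begin{equation}\label{dev}
\|U-U^y\|\le C\,\bar w_{\rm abs}^{\,2a_P},\qquad\frac{|J_k-J_k^y|}{J_k^y}+|\theta_k-\theta_k^y|\le\sum_DC_D\,\bar w_D^{\,2}.
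\end{equation}
Here $\bar w_{\rm abs}$ refers to the absorber of the block, and $C_D$ depends only on the device $D$ and on $M$. For two choices of the unknowns, the differences obey the same bounds multiplied by their distance. We take $\delta_D$ so small that $C_D\delta_D\ll1$. Since $\sum\delta_D\le1$, the right-hand sides of \eqref{dev} are then small, whatever the number of devices.

We insert the result in the error terms of \eqref{silent}. We integrate $\xi$ from $0$, $\zeta$ from $T$, and $c$ from $T/2$ or from $T$. Each of these integral operators has norm $O(1/\lambda)$ in the relevant weight. The error terms are bounded by the weight times $O(\kappa+\eps+\delta_D^{1/3})$, because $2a_{j-1}=\frac43a_j$. The same factor bounds their Lipschitz constants, both with respect to the unknowns and with respect to $(U,J,\theta)$ in the uniform norm. We obtain a contraction. This proves (b), as well as the existence and uniqueness of the stable solution with given $(y,\xi(0))$.

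By uniqueness, the stable and unstable solutions are bounded by the fast weights. Their tails are thus uniformly small in the original weights. This gives their continuity with respect to $y$ and to the coefficients of the system, even though nearby free orbits drift apart.

\medskip\noindent{\bf Second step: proof of (c).}
The solution of (b) also solves the problem in which all the devices are active, with node values at $T/2$ that are $o(1)$ times the weights. Consider the stable solution on $[0,T/2]$, followed by the unstable solution on $[T/2,T]$. At $T/2$ both pieces are bounded by the fast weights. Solving for $(U,J,\theta)$ from $y(T/2)$ therefore changes these variables by $o(1)$, uniformly on $[0,T]$; for the block we use \eqref{height}. So the concatenation is a fixed point of the contraction up to $o(1)$, and (c) follows.

\medskip\noindent{\bf Third step: the stable graph.}
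We now solve for $(U,J,\theta)$ forward from $t=0$. We let the unknowns range over the functions bounded by the fast weights, and we measure distances with the original weights. This is a complete metric space.

A change of the unknowns changes the wheels by $O((1+t)\sum C_D\delta_D^2)$, and the block by $O(\eps e^{\Lambda t})$, times the distance. The block appears only in the equations of the nodes of height $P$, where it is multiplied by such a node. The ratio of the fast weight to the original weight is $e^{-a_j\lambda t/4}$. It absorbs the factor $1+t$, and at height $P$ it absorbs the factor $e^{\Lambda t}$, by \eqref{height}. So we have a contraction again, and it defines the continuous map $G$.

The forcing of the block decays faster than $e^{-\Lambda t}$, so $\Phi_{-t}U(t)$ converges. The wheels converge exponentially to a free motion. This defines $y$, and \eqref{dev} holds.

By \eqref{silent}, the cone $|\zeta|>|\xi|/3$ is invariant and $\zeta$ grows in it, so the stable graph does not meet this cone. Finally, we may apply what precedes with the radius $2|\xi|$ for the absorber. The last equation of \eqref{silent} then bounds the nodes of height $j$ by $O(|\xi|^{2a_{j-1}})$. \qed

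\end{document}
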